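\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.65cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\ep}{\varepsilon}
\newcommand{\pd}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\ga}{\gamma}
\newcommand{\vp}{\varphi}
\newcommand{\sv}{\mathsf v}
\newcommand{\su}{\mathsf u}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
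\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\app}{\mathrm{app}}
\renewcommand{\div}{\operatorname{div}}

\title[Large-amplitude oscillations]{Justification of large-amplitude oscillations\\ for the multidimensional Euler equations\\ and for hyperbolic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct exact solutions of the form $U(t,x,\vp(t,x)/\ep)+O(\ep)$ whose oscillations have amplitude of order one and whose lifespan does not depend on $\ep$. The result holds in every dimension for the compressible and incompressible Euler equations, with oscillating velocity. Under a noncharacteristic condition, it also holds for linearly degenerate fields of general symmetrizable systems. This justifies Serre's modulation equations for data that are analytic in the slow variable. No analyticity is needed in the fast variable, and a local version of the result allows discontinuous profiles. We treat the wave as a stack of thin layers and use an idea from the desingularization of vortex sheets by Enciso, Fern\'andez and Meyer: each layer has to be analytic, but the dependence on the label of the layer does not.
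\end{abstract}

\maketitle

\section{Introduction}

Many models of continuum physics are quasilinear systems of first order,
\begin{equation}\label{E.sys}
\pd_tu+A_j(u)\,\pd_ju=0\,,
\end{equation}
for an unknown $u(t,x)\in\R^N$, with $x\in\R^d$. We sum over repeated indices and write $A(u,\xi):=\xi_jA_j(u)$. The main example is the compressible Euler system
\begin{equation}\label{E.gas}
(\pd_t+w\cdot\nabla)p+\varrho c^2\div w=0\,,\quad
\varrho(\pd_t+w\cdot\nabla)w+\nabla p=0\,,\quad
(\pd_t+w\cdot\nabla)S=0\,.
\end{equation}
Here $u=(p,w,S)$ consists of the pressure, the velocity and the entropy, and the density $\varrho(p,S)>0$ is an analytic function with $c^{-2}:=\pd_p\varrho>0$. We will also consider the incompressible Euler equations
\begin{equation}\label{E.inc}
\pd_tu+u\cdot\nabla u+\nabla p=0\,,\qquad \div u=0\,.
\end{equation}

Nonlinear geometric optics describes the solutions that oscillate at a short wavelength $\ep$. The best understood regime is the weakly nonlinear one, in which the amplitude is also of order $\ep$. The gradient is then bounded, and there is a general theory showing that the formal expansions describe exact solutions; see~\cite{Gues,JMR}.

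At the other end are the \emph{large-amplitude oscillations}
\begin{equation}\label{E.ansatz}
u^\ep(t,x)=U\Big(t,x,\frac{\vp(t,x)}\ep\Big)+O(\ep)\,,
\end{equation}
where the profile $U(t,x,\theta)$ is periodic in $\theta$. On a genuinely nonlinear field such a wave breaks in a time of order $\ep$, so one looks for it on a linearly degenerate field. Inserting $(U+\ep U')(t,x,\vp/\ep)$ in~\eqref{E.sys} leads to the \emph{modulation equations}: for some periodic corrector $U'$,
\begin{equation}\label{E.mod}
\left\{\begin{aligned}
&\big(\pd_t\vp+A(U,\nabla\vp)\big)\pd_\theta U=0\,,\\
&\pd_tU+A_j(U)\pd_jU+\big(\pd_t\vp+A(U,\nabla\vp)\big)\pd_\theta U'
+\big[(U'\cdot\pd_u)A\big](U,\nabla\vp)\,\pd_\theta U=0\,.
\end{aligned}\right.
\end{equation}
For~\eqref{E.inc}, with pressure $P(t,x)+\ep P'(t,x,\theta)$, they read
\begin{equation}\label{E.modinc}
\left\{\begin{aligned}
&\pd_t\vp+U\cdot\nabla\vp=0\,,\qquad \div U+\pd_\theta(U'\cdot\nabla\vp)=0\,,\\
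&\pd_tU+U\cdot\nabla U+(U'\cdot\nabla\vp)\,\pd_\theta U+\nabla P+\pd_\theta P'\,\nabla\vp=0\,.
\end{aligned}\right.
\end{equation}
The gradient of~\eqref{E.ansatz} has size $1/\ep$, so the classical theory controls such a solution only for times of order $\ep$. The justification problem asks whether exact solutions of the form~\eqref{E.ansatz} exist on a fixed time interval.

In one space dimension, these waves were studied by Serre~\cite{Serre1}. They were justified by E~\cite{E} for gas dynamics and, under structural assumptions, by Heibig~\cite{Heibig} and by Corli and Gu\`es~\cite{CorliGues}.

In several dimensions the formal theory is due to Serre~\cite{Serre2}. A related model for the convection of microstructure had been proposed by McLaughlin, Papanicolaou and Pironneau~\cite{MPP}. The obstacle to a justification is that an oscillating tangential velocity is a stack of shear layers. These are subject to the Kelvin--Helmholtz instability, with growth rates of order $1/\ep$. As a result, the modulation equations are in general ill posed in Sobolev spaces, and even an approximate solution with error $O(\ep^\infty)$ need not be close to an exact one; see~\cite{Serre2,Grenier2,CGM1}.

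We know of two groups of rigorous results in this setting. The first is due to Cheverry, Gu\`es and M\'etivier. In~\cite{CGM1} they analyze waves of amplitude $\ep^{1/2}$ and their instabilities; see also~\cite{Cheverry} for approximate solutions with other intermediate amplitudes. In~\cite{CGM2}, which is the closest work to ours, they justify waves of amplitude one under additional structure and polarization conditions. For~\eqref{E.gas} these are entropy waves, in which the velocity does not oscillate at leading order.

The second group consists of special flows whose velocity does oscillate. It includes the explicit three-dimensional shear flows of DiPerna and Majda~\cite{DM}, and the solutions that Cheverry and Gu\`es~\cite{CheverryGues} and Cheverry and Houbad~\cite{CH} obtain from Burgers-type equations. In these constructions the phase and the profile obey rigid compatibility conditions.

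Our aim is to solve the justification problem for general phases and profiles that are analytic in $x$. For the Euler equations the result can be summarized as follows. The precise statements, which include general systems and discontinuous profiles, are Theorems~\ref{T.hyp}, \ref{T.inc} and~\ref{T.rough}.

\begin{theorem}\label{T.intro}
Let $\vp_0$ be an analytic phase without critical points, and let $U_0=(p_0,w_0,S_0)$ be a profile that is analytic in $x$ and smooth and periodic in $\theta$. Assume that $p_0$ and $w_0\cdot\nabla\vp_0$ do not depend on $\theta$. Then there are $T>0$, a solution $(U,\vp)$ of the modulation equations with these initial data and, for all small $\ep$, smooth solutions $u^\ep$ of~\eqref{E.gas} on $[0,T]$ that satisfy~\eqref{E.ansatz} uniformly.

The analogous statement holds for~\eqref{E.inc} on the torus, where one can prescribe the initial velocity exactly.
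\end{theorem}

The condition on $p_0$ and $w_0\cdot\nabla\vp_0$ is just the first equation in~\eqref{E.mod} for a phase that moves with the fluid. There is no smallness or stability assumption.

The idea behind the proof comes from the work of Enciso, Fern\'andez and Meyer~\cite{EFM} on a single thin vortex layer; see also~\cite{BP} and the three-dimensional sequel~\cite{EFM3}. They decompose the layer into a continuum of moving sheets, and observe that the instability forces analyticity along each sheet but puts essentially no restriction on how the sheets are stacked. We apply this to about $1/\ep$ layers that fill a region of size one. Each sheet gets its own characteristic phase, and its label replaces the variable $\theta$. The term $(U'\cdot\nabla\vp)\pd_\theta U$, which would require analyticity in $\theta$, then disappears. The only unknowns that are still differentiated across the sheets are the Riemann invariants, and these are almost constant over a period. This structure takes the place of the Biot--Savart estimates in~\cite{EFM}.

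Several other ingredients are borrowed. Material labels are used in a similar way for the Benney and hydrostatic equations~\cite{Zakharov,Brenier}, and families of analytic flows with an arbitrary parameter appear in~\cite{Grenier1}. Our norms are a variant of the majorant algebras and analytic symbols of~\cite{Wagschal,BK,Sjostrand}. The strategy of beating a growth $e^{Ct/\ep}$ with an error $e^{-c/\ep}$ is the one that G\'erard used for the semiclassical Schr\"odinger equation~\cite{Gerard}.

Our results concern one phase and short times, and they do not cover data of finite regularity in $x$. In the hyperbolic case the $O(\ep)$ part of the initial datum is produced by the construction and cannot be chosen freely.

Section~\ref{S.setup} contains the hypotheses and the statements. In Section~\ref{S.proof} we prove the results for smooth profiles, assuming four propositions. These are established in Sections~\ref{S.contact}--\ref{S.trunc}, which deal in turn with the structure of the layer equations, their formal solution, the incompressible case and the truncation of the series. Discontinuous profiles are treated in Section~\ref{S.rough}.

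\section{Geometric setup and main results}\label{S.setup}

Let $\T:=\R/\Z$. For a function $f$ on $\T$, we write $\av f$ for its mean and $If$ for the primitive of $f-\av f$ with zero mean. The operators $\nabla$ and $\div$ act on $x$ only, and $\pd_t^{-1}:=\int_0^t$.

We assume that the matrices $A_j$ are analytic on an open set $\mathcal U\subset\R^N$, and that there is a smooth, symmetric, positive definite matrix $\Sigma(u)$ such that all the $\Sigma A_j$ are symmetric. Let $\la(u,\xi)$ be an analytic eigenvalue of $A(u,\xi)$ of constant multiplicity $m<N$ on an open set $\cW\subset\mathcal U\times(\R^d\setminus\{0\})$. We suppose that it is linearly degenerate and has a full set of Riemann invariants. That is, there is an analytic map $\sv:\cW\to\R^{N-m}$ with
\begin{equation}\label{E.LD}
\ker \sv_u=\ker(A-\la)\subset\ker\la_u\,.
\end{equation}
The subscripts $u$, $v$ and $\xi$ denote partial differentials. Since $\sv_u$ is onto, there are unique analytic matrices $K$ and $\beta$ such that
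\begin{equation}\label{E.K}
A-\la=K\sv_u\,,\qquad \la_u=\beta\,\sv_u\,.
\end{equation}
The square matrix $a:=\sv_uK$ represents $A-\la$ on $\R^N/\ker(A-\la)$. It is invertible because $A$ is diagonalizable.

The spatial domain $D$ is either a bounded open subset of $\R^d$ or $\T^d$. In the first case we fix a bounded smooth domain $D'\supset\overline D$, and in the second we set $D':=\T^d$. The initial phase $\vp_0$ is analytic on $\overline{D'}$, with $\nabla\vp_0\neq0$. On the torus this means that $\vp_0$ is analytic on $\R^d$ with $\vp_0(x+k)-\vp_0(x)\in\Z$ for $k\in\Z^d$, and we only consider those $\ep$ for which $1/\ep$ is an integer.

A \emph{profile} is a real function of $(x,\theta)\in\overline{D'}\times\T$ that extends holomorphically in $x$ to a fixed complex neighborhood of $\overline{D'}$. We call it \emph{smooth} if the extension is $C^\infty$, and \emph{bounded} if the extension is a bounded Borel function. A profile $U_0$ is \emph{admissible} if $(U_0,\nabla\vp_0)$ takes values in a compact subset of $\cW$ and, on $\overline{D'}$,
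\begin{align}
&v_0:=\sv(U_0,\nabla\vp_0)\ \text{ does not depend on }\theta\,,\label{E.pol}\\
&\det\av{a(U_0,\nabla\vp_0)^{-1}}\neq0\,.\label{E.nonchar}
\end{align}
For a smooth profile, \eqref{E.pol} is the first modulation equation with $\pd_t\vp=-\la$. Condition~\eqref{E.nonchar} says that the averaged equations can be solved for the time derivatives, so that $\{t=0\}$ is noncharacteristic for them. It holds whenever the oscillation of $U_0$ in $\theta$ is below a fixed threshold, which has nothing to do with $\ep$.

\begin{remark}\label{R.gas}
For~\eqref{E.gas} we take $\la=w\cdot\xi$, $\sv=(p,w\cdot\xi)$ and $\Sigma=\operatorname{diag}((\varrho c^2)^{-1},\varrho\,\mathrm{Id},1)$. Then
\[
a=\begin{pmatrix}0&\varrho c^2\\ |\xi|^2/\varrho&0\end{pmatrix},\qquad
\det\av{a^{-1}}=-\frac{\av\varrho\,\av{(\varrho c^2)^{-1}}}{|\nabla\vp_0|^2}\neq0\,.
\]
Thus every profile that satisfies~\eqref{E.pol} and stays in a compact set of states is admissible.
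\end{remark}

\begin{remark}
For a system of conservation laws, $A_j=\pd_uf_j$, and a smooth profile with $(A-\la)\pd_\theta U_0=0$, the existence of $\sv$ is automatic locally in $x$. Indeed, by linear degeneracy, the differential of $u\mapsto(\xi_jf_j(u)-\la u,\la)$ has kernel $\ker(A-\la)$. By the constant rank theorem, its range is constant along the loop $U_0(x_0,\cdot)$, which lies in a fiber. Composing the map with a projection onto that range gives $\sv$ near the loop.
\end{remark}

\begin{theorem}\label{T.hyp}
Let $U_0$ be a smooth admissible profile. There are positive constants $T,\ep_0,C$ and a solution $(U,\vp)$ of~\eqref{E.mod} of class $C^2$ on $[0,T]\times\overline D\times\T$, with initial value $(U_0,\vp_0)$ and with $\pd_t\vp+\la(U,\nabla\vp)=0$, for which the following holds. For each $\ep\le\ep_0$, the system~\eqref{E.sys} has a solution $u^\ep\in C^\infty([0,T]\times\overline D)$ such that
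\begin{equation}\label{E.main}
\sup_{[0,T]\times D}\big|u^\ep(t,x)-U\big(t,x,\vp(t,x)/\ep\big)\big|\le C\ep\,.
\end{equation}
\end{theorem}

For the incompressible equations we take $D=\T^d$ and the initial velocities
\begin{equation}\label{E.datainc}
u_0^\ep(x):=(U_0+\ep U_1)\big(x,\vp_0(x)/\ep\big)\,,
\end{equation}
where $U_0,U_1$ are smooth profiles. We make them divergence free by requiring that
\begin{equation}\label{E.divdata}
\nabla\vp_0\cdot\pd_\theta U_0=0\,,\qquad \div U_0+\nabla\vp_0\cdot\pd_\theta U_1=0\,,\qquad \div U_1=0\,.
\end{equation}
Every $U_0$ with $\nabla\vp_0\cdot\pd_\theta U_0=0$ and $\div\av{U_0}=0$ can be completed in this way. One takes $(U_1)_i:=\pd_jW_{ij}$, where $W$ is the antisymmetric matrix $|\nabla\vp_0|^{-2}(IU_0\otimes\nabla\vp_0-\nabla\vp_0\otimes IU_0)$.

\begin{theorem}\label{T.inc}
Let $d\ge2$ and assume~\eqref{E.divdata}. There are positive constants $T,\ep_0,C$ and a $C^2$ solution $(U,\vp)$ of~\eqref{E.modinc} with initial value $(U_0,\vp_0)$ such that, for each $\ep\le\ep_0$, the solution $u^\ep$ of~\eqref{E.inc} with datum~\eqref{E.datainc} is smooth on $[0,T]\times\T^d$ and satisfies~\eqref{E.main}.
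\end{theorem}

In particular, the oscillations act on the mean flow even in two dimensions. The example of~\cite{DM} is three-dimensional, and the planar examples of~\cite{CheverryGues} are local.

\begin{corollary}\label{C.weak}
There is a sequence of smooth solutions of~\eqref{E.inc}, bounded in $L^\infty([0,T]\times\T^2)$, whose weak-$*$ limit is a $C^1$ field that vanishes at $t=0$ but not identically. The limit is therefore not a solution of~\eqref{E.inc}.
\end{corollary}

Our last result assumes no regularity in $\theta$, so it concerns weak solutions. We suppose that
\begin{equation}\label{E.lahat}
\la=\hat\la(\sv,\xi)\quad\text{on }\cW
\end{equation}
for an analytic function $\hat\la$. We call a pair of analytic functions $(\eta(u),q(u))\in\R\times\R^d$ a \emph{compatible conservation law} if, for some analytic $Q$,
\begin{equation}\label{E.compat}
\pd_uq_j=\eta_uA_j\,,\qquad q\cdot\xi-\la\eta=Q(\sv,\xi)\,.
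\end{equation}
The second identity is the Rankine--Hugoniot condition between states with the same invariants. For~\eqref{E.gas}, condition~\eqref{E.lahat} holds, and mass, momentum, energy and entropy are compatible, with $Q=0$, $p\,\xi$, $p\,w\cdot\xi$ and $0$ respectively.

\begin{theorem}\label{T.rough}
Assume~\eqref{E.lahat}, let $D\subset\R^d$, and let $U_0$ be a bounded admissible profile. Given $y_*\in\R$, there is $T>0$ such that the following holds on
\[
\Omega:=(0,T)\times\{x\in D:|\vp_0(x)-y_*|<T\}\,.
\]
For all small $\ep$ there are uniformly bounded functions $u^\ep$, with $u^\ep(0,x)=U_0(x,\vp_0(x)/\ep)+O(\ep)$, such that $\pd_t\eta(u^\ep)+\div q(u^\ep)=0$ in $\mathcal D'(\Omega)$ for every compatible conservation law. Moreover,
\[
\lim_{\ep\to0}\big\|u^\ep-U(t,x,\vp/\ep)\big\|_{L^1(\Omega)}=0\,,
\]
where $(U,\vp)$ has initial value $(U_0,\vp_0)$ and is given by the layer form of the modulation equations, that is, by~\eqref{E.defU} below.
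\end{theorem}

For a piecewise constant profile, these solutions contain on the order of $1/\ep$ curved contact discontinuities, which in gas dynamics can be vortex sheets.

\section{Proof of the main results}\label{S.proof}

Here we prove Theorems~\ref{T.hyp} and~\ref{T.inc} and Corollary~\ref{C.weak}. By Remark~\ref{R.gas}, they contain Theorem~\ref{T.intro}. We first rewrite the equations for a family of layers. We then solve the new system by formal series in $(t,\ep)$ whose coefficients grow at most factorially. Finally, we truncate the series at an order comparable to $1/\ep$ and remove the exponentially small error that is left.

\subsection*{Step 1: Derivation of the layer equations}

We describe the layer with label $l\in\R$ as the zero set of a function $\psi(\cdot,\cdot,l)$ of the form
\begin{equation}\label{E.psi}
\psi(t,x,l)=\Phi(t,x)-\ep\,\Theta(t,x,l)\,,\qquad J:=\pd_l\Theta>0\,,
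\end{equation}
where $\Theta-l$ is $1$-periodic in $l$. The function $J$ measures the relative thickness of the layers. Each layer carries a state $u(t,x,l)$, which is also periodic in $l$. Let $l^\ep(t,x)$ be the label for which $\psi(t,x,l^\ep)=0$. Then
\begin{equation}\label{E.label}
\ep\,\nabla_{t,x}l^\ep=\big(J^{-1}\nabla_{t,x}\psi\big)(t,x,l^\ep)\,.
\end{equation}
Hence the left-hand side of~\eqref{E.sys}, for the function $u(t,x,l^\ep(t,x))$, is the value at $l^\ep$ of $\cR/(\ep J)$, where
\begin{equation}\label{E.res}
\cR:=\ep J\big(\pd_tu+A_j(u)\pd_ju\big)+\big(\pd_t\psi+A(u,\nabla\psi)\big)\pd_lu\,.
\end{equation}
The same is true for~\eqref{E.inc} with
\begin{equation}\label{E.resinc}
\cR:=\begin{pmatrix}
\ep J(\pd_tu+u\cdot\nabla u+\nabla p)+(\pd_t\psi+u\cdot\nabla\psi)\pd_lu+\pd_lp\,\nabla\psi\\[2pt]
\ep J\div u+\nabla\psi\cdot\pd_lu
\end{pmatrix}.
\end{equation}

We require every layer to be characteristic, $\pd_t\psi+\la(u,\nabla\psi)=0$. By~\eqref{E.K}, the derivative $\pd_lu$ then enters~\eqref{E.res} only through $\ga:=\sv_u\pd_lu/(\ep J)$. We regard $\xi=\nabla\psi$, $J$ and $v=\sv(u,\xi)$ as independent unknowns, and consider the \emph{effective system}
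\begin{equation}\label{E.eff}
\left\{\begin{aligned}
&\pd_tu+A_j\pd_ju+K\ga=0\,,\qquad \pd_t\xi+\nabla\la=0\,,\qquad \pd_tJ+\la_\xi\cdot\nabla J=J\beta\ga\,,\\
&\pd_lv=\ep\,(J\ga-\sv_\xi\nabla J)\,,
\end{aligned}\right.
\end{equation}
in which $\ga$ is now defined by
\begin{equation}\label{E.gamma}
\ga:=-a^{-1}\big(\pd_tv+\sv_uA_j\pd_ju+\sv_\xi\nabla\la\big)\,.
\end{equation}
All coefficients are evaluated at $(u,\xi)$, and $\nabla\la$ is the gradient of the composite function. The initial conditions are
\begin{equation}\label{E.init}
\xi=\nabla\vp_0\,,\qquad J=1\,,\qquad v=\sv(u,\xi)\qquad\text{at }t=0\,.
\end{equation}
The point of~\eqref{E.eff} is that the strongly oscillating unknowns $u$ and $J$ are never differentiated in $l$. The next result, proved in Section~\ref{S.contact}, takes us back to the original problem.

\begin{proposition}\label{P.contact}
Let $(v,u,\xi,J)$ be a formal power series in $(t,\ep)$ that solves~\eqref{E.eff}--\eqref{E.init}, and set $\psi:=\vp_0-\ep l-\pd_t^{-1}\la(u,\xi)$. Assume that either
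\begin{itemize}
\item[(a)] the coefficients of the series are smooth in $(x,l)$, or
\item[(b)] condition~\eqref{E.lahat} holds, the coefficients and all their $x$-derivatives are bounded Borel functions, and the equation for $\pd_lv$ holds in integrated form.
\end{itemize}
Then
\begin{equation}\label{E.constraints}
v=\sv(u,\xi)\,,\qquad\nabla\psi=\xi\,,\qquad\pd_l\psi=-\ep J\,.
\end{equation}
In case {\rm(a)} the series~\eqref{E.res} vanishes. In case {\rm(b)}, every compatible conservation law satisfies
\begin{equation}\label{E.conslayer}
\ep\big[\pd_t(J\eta(u))+\div(Jq(u))\big]+\pd_lQ(v,\xi)=0\,.
\end{equation}
The same statements hold for series in $t$ alone, with $\ep=1$ and $l$ in an interval.
\end{proposition}

For a periodic solution, $\psi+\ep l$ is periodic in $l$, so~\eqref{E.constraints} gives $\av J=1$. Thus $\psi$ has the form~\eqref{E.psi}, with
\begin{equation}\label{E.PhiTheta}
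\Phi:=\av{\psi+\ep l}\,,\qquad\Theta:=l+IJ\,.
\end{equation}

\subsection*{Step 2: Formal solution of the effective system}

Set $s:=d+2$ and $\sigma:=2d+6$. For smooth profiles, let $\cB:=H^\sigma(D'\times\T)$, which embeds in $C^{s+2}$. For bounded profiles, let $\cB$ be the space of bounded Borel functions on $D'\times\T$ with the supremum norm. We scale the norm of $\cB$ so that it is submultiplicative. Given $\ka,R\in(0,1]$, we denote by $\cA$ the Banach space of formal series
\[
f=\sum_{j,k\ge0}f_{jk}(x,l)\,\frac{t^j}{j!}\,\ep^k
\]
for which the norm
\begin{equation}\label{E.norm}
\|f\|:=\sum_{n\ge0}\frac{N_n(f)}{n!}\,,\qquad
N_n(f):=R^n\sum_{j+k+|\alpha|=n}\ka^{j+2k}\,\|\pd_x^\alpha f_{jk}\|_\cB\,,
\end{equation}
is finite. We use the same notation for vectors and matrices. This norm encodes analyticity in $(t,x)$ and factorial divergence in $\ep$, but only a fixed amount of regularity in $l$.

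The following two results are proved in Sections~\ref{S.major} and~\ref{S.inc}.

\begin{proposition}\label{P.formal}
Let $U_0$ be an admissible profile, smooth or bounded, and set $V_\ini:=(v_0,U_0,\nabla\vp_0,1)$. There are $R,C>0$ such that, for every small enough $\ka$, the problem~\eqref{E.eff}--\eqref{E.init} has a solution $V=(v,u,\xi,J)\in\cA$ with $V_{00}=V_\ini$ and $\|V-V_\ini\|\le C\ka$. If $U_0$ is smooth, so are all the coefficients $V_{jk}$.
\end{proposition}

\begin{proposition}\label{P.formalinc}
Under the hypotheses of Theorem~\ref{T.inc}, there are $R,\ka>0$ and series $u$, $p$, $\Phi-\vp_0$ and $\Theta-l$ in $\cA$, with $\Phi$ independent of $l$, for which~\eqref{E.resinc} vanishes and
\[
u=U_0+\ep U_1\,,\qquad\Phi=\vp_0\,,\qquad\Theta=l\qquad\text{at }t=0\,.
\]
\end{proposition}

For $f\in\cA$, let $f^{(k)}:=\sum_jf_{jk}t^j/j!$ be the coefficient of $\ep^k$. By~\eqref{E.norm}, this series converges in $\cB$ for $|t|<\ka R$. In all cases we define the phase and the profile, for small $t$, by
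\begin{equation}\label{E.defU}
\vp:=\Phi^{(0)}\,,\qquad U\big(t,x,\Theta^{(0)}(t,x,l)-\Phi^{(1)}(t,x)\big):=u^{(0)}(t,x,l)\,.
\end{equation}
This makes sense because $\pd_l\Theta^{(0)}$ is close to $1$. At $t=0$ we recover $(U_0,\vp_0)$. Note that the correction $\ep\Phi^{(1)}$ of the phase shifts the profile by an amount of order one.

\begin{remark}
For~\eqref{E.gas}, the leading order of the effective system is
\begin{gather*}
\pd_t(J\varrho)+\div(J\varrho w)=0\,,\qquad \varrho(\pd_t+w\cdot\nabla)w+\nabla p+\ga_1\nabla\vp=0\,,\\
(\pd_t+w\cdot\nabla)S=(\pd_t+w\cdot\nabla)\vp=0\,,\qquad\av J=1\,,\qquad\av{J\ga_1}=0\,,
\end{gather*}
with $p$ and $\vp$ independent of $l$. This is a multiphase model with a single pressure and volume fractions $J$. The phases slide along the level sets of $\vp$, and $\ga_1$ is the reaction that keeps them there.
\end{remark}

\subsection*{Step 3: From formal to exact solutions}

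Suppose now that the profile is smooth. The last ingredient is proved in Section~\ref{S.trunc}.

\begin{proposition}\label{P.app}
In the setting of Theorem~\ref{T.hyp} or~\ref{T.inc}, there are $T_1,c_0,C>0$ such that~\eqref{E.defU} is a $C^2$ solution of the modulation equations on $[0,T_1]$. Moreover, for small $\ep$, there is a function $u_\app$ on $[0,T_1]\times\overline{D'}$ (and a pressure, in the incompressible case) that solves the equations up to an error $r^\ep$, with
\begin{gather}
\big\|u_\app-U(t,x,\vp/\ep)\big\|_{L^\infty}\le C\ep\,,\label{E.app1}\\
\|\ep\pd_tu_\app\|_{L^\infty}+\sum_{|\alpha|\le s+1}\|(\ep\pd_x)^\alpha u_\app\|_{L^\infty}\le C\,,\qquad
\sum_{|\alpha|\le s}\|(\ep\pd_x)^\alpha r^\ep\|_{L^\infty}\le Ce^{-c_0/\ep}\,.\label{E.app2}
\end{gather}
In the hyperbolic case, $u_\app$ is smooth and takes values in a fixed compact subset of $\mathcal U$.
\end{proposition}

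We will use the classical local theory for symmetrizable systems~\cite{Kato,Majda} and for~\eqref{E.inc}~\cite[Chapter~3]{MB}. It says that, since $s>d/2+1$, smooth data give a smooth solution, which persists as long as its $H^s$ norm stays bounded and its values stay in a compact subset of the domain of the coefficients.

\begin{proof}[Proof of Theorem~\ref{T.hyp}]
Take cutoffs $\chi,\chi_1\in C_c^\infty(D')$ with values in $[0,1]$, such that $\chi=1$ on $D$ and $\chi_1=1$ on the support of $\chi$. On the torus, take $\chi=\chi_1=1$. We solve
\begin{equation}\label{E.corr}
\pd_tg+\chi A_j(u_\app+g)\pd_jg+\chi\big[A_j(u_\app+g)-A_j(u_\app)\big]\pd_ju_\app=-\chi r^\ep\,,\qquad g|_{t=0}=0\,,
\end{equation}
on $\R^d$ or $\T^d$. This system is symmetrized by $\widetilde\Sigma:=\chi_1\Sigma(u_\app+g)+(1-\chi_1)\mathrm{Id}$, and $u^\ep:=u_\app+g$ solves~\eqref{E.sys} on $D$.

We pass to the variables $(t',x'):=(t,x)/\ep$. By~\eqref{E.app2}, the derivatives of $u_\app$ in $x'$ up to order $s+1$, and its first derivative in $t'$, are bounded uniformly in $\ep$. The source term is $O(\ep^{-d/2}e^{-c_0/\ep})$ in $H^s_{x'}$. Let
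\[
E^2:=\sum_{|\alpha|\le s}\int\widetilde\Sigma\,\pd_{x'}^\alpha g\cdot\pd_{x'}^\alpha g\,dx'\,.
\]
As long as $E$ is below a small fixed constant, the usual $H^s$ energy estimate gives
\begin{equation}\label{E.gronwall}
\frac{dE}{dt'}\le C_*\big(E+\ep^{-d/2}e^{-c_0/\ep}\big)\,,
\end{equation}
with $C_*$ independent of $\ep$. Therefore $E\le\ep^{-d/2}e^{(C_*t-c_0)/\ep}$. Set $T:=\min\{T_1,c_0/(2C_*)\}$. By continuity, for small $\ep$ the function $g$ is smooth on $[0,T]$ and exponentially small in $L^\infty$. Now~\eqref{E.main} follows from~\eqref{E.app1}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.inc}]
Let $\PP$ be the Leray projector and $\tilde u:=\PP u_\app$. The function $\div u_\app$ is a component of $r^\ep$. Hence $u_\app-\tilde u=\nabla\Delta^{-1}\div u_\app$ is exponentially small in $H^{s+1}(\T^d)$, and
\[
\tilde r:=\pd_t\tilde u+\PP(\tilde u\cdot\nabla\tilde u)
\]
is exponentially small in $H^s(\T^d)$. The construction in Section~\ref{S.trunc} gives $u_\app(0)=u_0^\ep$, so $g:=u^\ep-\tilde u$ solves
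\[
\pd_tg+\PP\big((\tilde u+g)\cdot\nabla g+g\cdot\nabla\tilde u\big)=-\tilde r\,,\qquad\div g=0\,,\qquad g|_{t=0}=0\,.
\]
In the variables $(t',x')$, the field $\tilde u$ is the sum of a term bounded in $W^{s+1,\infty}$ and a small term in $H^{s+1}$. The Sobolev constants on the torus of side $1/\ep$ are uniform. Thus $E:=\|g\|_{H^s_{x'}}$ satisfies~\eqref{E.gronwall}, with a smaller $c_0$, as long as $E\le1$. We conclude as before.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C.weak}]
Take $\vp_0=x_2$ and $U_0=f(x)\sin(2\pi\theta)\,e_1$, where $f$ is analytic and $\pd_1\pd_2(f^2)\not\equiv0$. We may reduce $T$ so that $\nabla\vp\ne0$. By~\eqref{E.main}, $u^\ep$ and $u^\ep\otimes u^\ep$ converge weakly-$*$ to $\bar u:=\av U$ and $\av{U\otimes U}$. Hence $\pd_t\bar u+\PP\div\av{U\otimes U}=0$. At $t=0$ we have $\bar u=0$ and $\pd_t\bar u=-\frac12\PP(\pd_1(f^2)e_1)\ne0$. A $C^1$ solution of~\eqref{E.inc} conserves energy, so $\bar u$ is not one.
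\end{proof}

\section{Contact-type equations}\label{S.contact}

\begin{proof}[Proof of Proposition~\ref{P.contact}]
By the equations for $u$ and $\xi$ and the definition of $\ga$,
\[
\pd_t\big[\sv(u,\xi)\big]=-\sv_uA_j\pd_ju-a\ga-\sv_\xi\nabla\la=\pd_tv\,.
\]
Together with~\eqref{E.init}, this gives $v=\sv(u,\xi)$. The identity $\nabla\psi=\xi$ is the integrated equation for $\xi$. It remains to show that $h:=\pd_l\psi+\ep J$, which is zero at $t=0$, vanishes identically. Note that $\pd_l\xi=\nabla h-\ep\nabla J$.

\medskip\noindent\emph{Case} (a). Differentiating $v=\sv(u,\xi)$ in $l$ and using~\eqref{E.eff}, we get
\begin{equation}\label{E.dlu}
\sv_u\pd_lu=\ep J\ga-\sv_\xi\nabla h\,.
\end{equation}
Since $\la_u=\beta\sv_u$, it follows that
\begin{equation}\label{E.h}
\pd_th=-\beta\sv_u\pd_lu-\la_\xi\cdot\pd_l\xi+\ep J\beta\ga-\ep\la_\xi\cdot\nabla J=(\beta\sv_\xi-\la_\xi)\cdot\nabla h\,.
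\end{equation}
By induction on the power of $t$, $h=0$. Now~\eqref{E.K} and~\eqref{E.dlu} yield
\[
\big(\pd_t\psi+A(u,\nabla\psi)\big)\pd_lu=K\sv_u\pd_lu=\ep JK\ga=-\ep J(\pd_tu+A_j\pd_ju)\,,
\]
that is, $\cR=0$.

\medskip\noindent\emph{Case} (b). We cannot differentiate $u$ in $l$. However, the coefficients of $v$ and their $x$-derivatives are Lipschitz in $l$. Since $\pd_t\psi=-\hat\la(v,\nabla\psi)$, induction on the power of $t$ shows that the same is true of $\psi$. Differentiating~\eqref{E.lahat} gives $\hat\la_v=\beta$ and $\hat\la_\xi=\la_\xi-\beta\sv_\xi$. Hence, for almost every $l$,
\[
\pd_th=-\ep\beta(J\ga-\sv_\xi\nabla J)-\hat\la_\xi\cdot(\nabla h-\ep\nabla J)+\ep J\beta\ga-\ep\la_\xi\cdot\nabla J=-\hat\la_\xi\cdot\nabla h\,.
\]
This is again~\eqref{E.h}, so $h=0$.

Similarly, differentiating~\eqref{E.compat} gives $Q_v=\eta_uK-\eta\beta$ and $Q_v\sv_\xi+Q_\xi=q-\eta\la_\xi$. Therefore
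\begin{align*}
\pd_lQ(v,\xi)&=\ep\big[J(\eta_uK-\eta\beta)\ga-(q-\eta\la_\xi)\cdot\nabla J\big]\\
&=\ep\big[J\eta_uK\ga-\eta\,\pd_tJ-q\cdot\nabla J\big]\,.
\end{align*}
The equation for $u$ implies $\pd_t\eta(u)+\div q(u)=-\eta_uK\ga$, and~\eqref{E.conslayer} follows. None of these computations uses periodicity or the fact that $\ep$ is a formal variable.
\end{proof}

\section{Majorant estimates}\label{S.major}

This section contains the proof of Proposition~\ref{P.formal}. We begin with three lemmas. The first says that a factor $\ep$ absorbs a derivative, just as a time integral does.

\begin{lemma}\label{L.alg}
For $f,g\in\cA$ and $1\le i\le d$,
\[
\|fg\|,\ \|\pd_t^{-1}(f\pd_tg)\|\le\|f\|\|g\|\,,\qquad
\|\pd_t^{-1}(f\pd_ig)\|,\ \|\ep f\pd_tg\|,\ \|\ep f\pd_ig\|\le\ka\|f\|\|g\|\,.
\]
Also $\|\ep f\|\le\ka\|f\|$ and $\|f|_{t=0}\|\le\|f\|$. A bounded operator on $\cB$ that commutes with $\pd_x$ acts on $\cA$ with the same bound.
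\end{lemma}

\begin{proof}
In the Leibniz formula for $\pd^\alpha(fg)_{jk}$, the term containing $\pd^{\alpha'}f_{j'k'}$ has the coefficient $\binom j{j'}\binom\alpha{\alpha'}$. Let $n:=j+k+|\alpha|$ and $n':=j'+k'+|\alpha'|$. Vandermonde's identity gives
\begin{equation}\label{E.vander}
\binom j{j'}\binom\alpha{\alpha'}\le\binom j{j'}\binom k{k'}\binom\alpha{\alpha'}\le\binom n{n'}\,.
\end{equation}
Thus $N_n(fg)\le\sum_{n'}\binom n{n'}N_{n'}(f)N_{n-n'}(g)$, which proves the product estimate. From the definition,
\begin{gather*}
N_n(\pd_ig)\le R^{-1}N_{n+1}(g)\,,\qquad N_n(\pd_tg)\le(\ka R)^{-1}N_{n+1}(g)\,,\\
N_{n+1}(\pd_t^{-1}f)=\ka RN_n(f)\,,\qquad N_{n+1}(\ep f)=\ka^2RN_n(f)\,,
\end{gather*}
and $N_0(\pd_t^{-1}f)=N_0(\ep f)=0$. The four estimates with derivatives follow from these relations and the inequality
\[
\frac1{(n+1)!}\binom n{n'}\le\frac1{n'!\,(n-n'+1)!}\,.
\]
The remaining assertions are immediate from~\eqref{E.norm}.
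\end{proof}

\begin{lemma}\label{L.comp}
Let $W$ be a profile (smooth if $\cB=H^\sigma$), and let $G$ be analytic near the closure of its range. There are $R_0,r_0,C>0$ such that, for all $R\le R_0$ and $\ka\le1$, the map
\[
X\mapsto G(W+X):=\sum_\mu\frac{\pd^\mu G(W)}{\mu!}X^\mu
\]
is bounded by $C$ and $C$-Lipschitz on the ball of radius $r_0$ in $\cA$.
\end{lemma}

\begin{proof}
The function $G(W(x,l)+h)$ is holomorphic in $(x,h)$ on a fixed complex neighborhood of $\overline{D'}\times\{0\}$. It is bounded there, and in the smooth case so are its first $\sigma$ derivatives in $l$. Cauchy's estimates give $\|\pd_x^\alpha[\pd^\mu G(W)]\|_\cB\le C^{1+|\alpha|+|\mu|}\alpha!\,\mu!$. For small $R$ we deduce that $\|\pd^\mu G(W)\|\le C^{1+|\mu|}\mu!$, with a larger $C$. The result follows because $\cA$ is a Banach algebra.
\end{proof}

If $X_{00}=0$, this is the usual substitution of formal series.

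\begin{lemma}\label{L.fix}
Let $C,r_0>0$ and $\nu\in\mathbb N$. There are $c_1,C_1>0$, depending only on these numbers, with the following property. Let $\cT$ map the ball of radius $r_0$ in a product of $\nu$ Banach spaces into that product, which carries the sum norm. Suppose that, for $1\le i\le\nu$,
\begin{equation}\label{E.triang}
\|\cT_i(X)-\cT_i(X')\|\le C\sum_{j<i}\|X_j-X_j'\|+C\big(\ka+\|X\|+\|X'\|\big)\|X-X'\|\,.
\end{equation}
If $\ka\le c_1$ and $\|\cT(0)\|\le c_1$, then $\cT$ has a fixed point with $\|X\|\le C_1\|\cT(0)\|$.
\end{lemma}

\begin{proof}
Use the equivalent norm $|X|:=\sum_i(1+4C)^{-i}\|X_i\|$. The first terms on the right of~\eqref{E.triang} contribute at most $\frac14|X-X'|$ to $|\cT(X)-\cT(X')|$. So do the second ones on a small fixed ball, if $\ka$ is small. When $\cT(0)$ is small, $\cT$ maps this ball to itself, and the contraction principle applies.
\end{proof}

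\begin{proof}[Proof of Proposition~\ref{P.formal}]
Write $z:=(u,\xi,J)$, $z_\ini:=(U_0,\nabla\vp_0,1)$ and $V=(v,z)$. After substituting~\eqref{E.gamma}, the effective system takes the form
\begin{equation}\label{E.abstract}
\pd_lv=\ep H(V)\,,\quad H(V):=-b(z)\pd_tv+F_j(z)\pd_jz\,,\qquad\quad
\pd_tz=M(z)\pd_tv+G_j(z)\pd_jz\,,
\end{equation}
where $b=Ja^{-1}$, $F_j$, $M$ and $G_j$ are analytic matrices.

Since $\sv_u$ has the analytic right inverse $\sv_u^T(\sv_u\sv_u^T)^{-1}$, the implicit function theorem provides an analytic map $\su(u,\xi,h)$ with
\[
\su(u,\xi,0)=u\,,\qquad\sv\big(\su(u,\xi,h),\xi\big)=\sv(u,\xi)+h\,.
\]
It is defined for small $h$ and for $(u,\xi)$ near the range of $(U_0,\nabla\vp_0)$. Set
\begin{equation}\label{E.Z}
\cZ(V):=\Big(\su\big(U_0,\nabla\vp_0,v|_{t=0}-v_0\big),\nabla\vp_0,1\Big)+\pd_t^{-1}\big(M\pd_tv+G_j\pd_jz\big)\,.
\end{equation}
The identity $z=\cZ(V)$ implies both the equation for $z$ and the initial conditions~\eqref{E.init}.

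We look for $v=v_0+X_1+X_2$ and $z=z_\ini+X_3$. Here the $X_i\in\cA$ have no constant term, $\av{X_1}=0$, and $X_2$ is independent of $l$. We solve $X=\cT(X)$ for
\[
\cT_1:=\ep IH(V)\,,\qquad
\cT_2:=\pd_t^{-1}\Big(\av b^{-1}\av{F_j\pd_jz-b\,\pd_tX_1}\Big)\,,\qquad
\cT_3:=\cZ(V)-z_\ini\,.
\]
These maps preserve the conditions imposed on the $X_i$. The equation $X_2=\cT_2$ says that $\av{H(V)}=0$. Since $v_0$ is independent of $l$ by~\eqref{E.pol}, the equation $X_1=\cT_1$ then gives $\pd_lv=\ep H(V)$.

Fix $R$ and $r_0$ so that Lemma~\ref{L.comp} applies to all the coefficients, to $\la$ and to $\su$. By~\eqref{E.nonchar}, it also applies to matrix inversion at $\av{b(z_\ini)}$. All these quantities, including $\av b^{-1}$, are then bounded Lipschitz functions of $X$, uniformly in $\ka$.

We now check~\eqref{E.triang} using Lemma~\ref{L.alg}. The map $\cT_1$, and the terms of $\cT_2$ and $\cT_3$ with a spatial derivative, have size and Lipschitz constant at most $C\ka$. The terms with a time derivative have the form $\pd_t^{-1}(f(X)\pd_tX_j)$, possibly averaged in $l$, and they occur in $\cT_i$ only for $j<i$. They satisfy
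\[
\big\|\pd_t^{-1}\big(f(X)\pd_tX_j-f(X')\pd_tX_j'\big)\big\|\le C\|X_j-X_j'\|+C\|X'\|\|X-X'\|\,.
\]
The remaining term of $\cT_3$ is a Lipschitz function of $X_1+X_2$ that vanishes at $0$. Thus~\eqref{E.triang} holds and $\|\cT(0)\|\le C\ka$. Lemma~\ref{L.fix} gives the solution.

Finally, the coefficient $(\cT_1)_{jk}$ involves only coefficients of $X$ with a lower power of $\ep$. For $i=2,3$, the coefficient $(\cT_i)_{jk}$ involves only those $(X_{i'})_{j'k'}$ with $j'\le j$ and $k'\le k$, and with $i'<i$ if $(j',k')=(j,k)$. Induction on $(k,j,i)$, in lexicographic order, shows that all the coefficients are smooth when $U_0$ is.
\end{proof}

\section{Incompressible layers}\label{S.inc}

For~\eqref{E.inc}, the role of the Riemann invariants is played by $p$ and $v=u\cdot\xi$. The new feature is that the mean pressure is determined by an elliptic equation.

\begin{proof}[Proof of Proposition~\ref{P.formalinc}]
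The unknowns are the scalars $p$ and $v$ and the vector $z=(u,\xi,J)$. We set
\begin{gather*}
\Gamma:=u\cdot\nabla v+\xi\cdot(u\cdot\nabla u+\nabla p)\,,\qquad
\ga:=-\frac{\pd_tv+\Gamma}{|\xi|^2}\,,\qquad b:=\frac J{|\xi|^2}\,,\\
\cP(J,u):=(-\Delta)^{-1}\pd_i\pd_j\av{Ju_iu_j}\,.
\end{gather*}
The operators $(-\Delta)^{-1}\pd_i\pd_j$ are bounded on $\cB=H^\sigma(\T^{d+1})$ and commute with $\pd_x$. Let $v_0:=U_0\cdot\nabla\vp_0$ and $p_0:=\cP(1,U_0)$, which do not depend on $l$. We write
\[
p=p_0+p^*+X_4\,,\qquad v=v_0+v^*+X_2\,,\qquad z=(U_0,\nabla\vp_0,1)+X_3\,,\qquad X_1:=(p^*,v^*)\,.
\]
As before, the $X_i$ have no constant term, $\av{X_1}=0$, and $X_2$ and $X_4$ are independent of $l$. Consider the map
\begin{align*}
\cT_1&:=\ep I\big(J\ga,\,-\div(Ju)\big)\,,\\
\cT_2&:=\ep\av{U_1}\cdot\nabla\vp_0-\pd_t^{-1}\Big(\av b^{-1}\av{b\,(\pd_tv^*+\Gamma)}\Big)\,,\\
\cT_3&:=(\ep U_1,0,0)-\pd_t^{-1}\big(u\cdot\nabla u+\nabla p+\ga\xi,\ \nabla v,\ \div(Ju)\big)\,,\\
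\cT_4&:=\cP(J,u)-p_0-\av{Jp^*}\,.
\end{align*}
The only time derivatives that are not multiplied by $\ep$ are $\pd_tv^*$ in $\cT_2$ and $\pd_t(v^*+X_2)$ in $\cT_3$. The component $\cT_4$ is a Lipschitz function of $X_1$ and $X_3$ that vanishes at $0$. The estimates of Section~\ref{S.major} therefore give~\eqref{E.triang} and $\|\cT(0)\|\le C\ka$, and there is a fixed point for small $R$ and $\ka$.

The equation $X_2=\cT_2$ means that $\av{J\ga}=0$. With $\mu:=\av J$, we obtain
\begin{equation}\label{E.effinc}
\begin{gathered}
\pd_tu+u\cdot\nabla u+\nabla p+\ga\xi=0\,,\qquad\pd_t\xi+\nabla v=0\,,\qquad\pd_tJ+\div(Ju)=0\,,\\
\pd_lp=\ep J\ga\,,\qquad\pd_lv=\ep\,\pd_t(J-\mu)\,,\qquad\av{Jp}=\cP(J,u)+(\mu-1)\av p\,.
\end{gathered}
\end{equation}

We first show that $\mu=1$. The equations for $\xi$ and $v$ give $\pd_l\xi=-\ep\nabla(J-\mu)$. Integrating by parts in $l$,
\[
\ep\av{J\ga\xi}=\av{\pd_lp\;\xi}=\ep\av{p\,\nabla(J-\mu)}\,.
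\]
Hence $\av{J\nabla p+J\ga\xi}=\nabla\av{Jp}-\av p\nabla\mu=\nabla\cP+(\mu-1)\nabla\av p$, and so
\[
\pd_t\av{Ju}+\div\av{Ju\otimes u}+\nabla\cP+(\mu-1)\nabla\av p=0\,.
\]
We take the divergence, and use $\pd_t\mu=-\div\av{Ju}$ and the definition of $\cP$. This gives
\[
\pd_t^2\mu=\div\big((\mu-1)\nabla\av p\big)\,.
\]
At $t=0$ we have $\mu=1$ and, by~\eqref{E.divdata}, $\pd_t\mu=-\div\av{U_0+\ep U_1}=0$. By induction on the power of $t$, $\mu=1$. Consequently,
\begin{equation}\label{E.dlinc}
\pd_lv=\ep\,\pd_tJ=-\ep\div(Ju)\,,\qquad\pd_l\xi=-\ep\nabla J\,.
\end{equation}

Next, $\pd_t(u\cdot\xi)=\pd_tv$ by the definition of $\ga$. At $t=0$, the functions $u\cdot\xi$ and $v$ have the same mean by the choice of $\cT_2$. They have the same $l$-derivative there by~\eqref{E.divdata} and~\eqref{E.dlinc}. Thus $v=u\cdot\xi$.

Finally, let $\psi:=\vp_0-\ep l-\pd_t^{-1}v$. Then $\nabla\psi=\xi$, $\pd_l\psi=-\ep J$ and $\pd_t\psi+u\cdot\nabla\psi=0$. We define $\Phi$ and $\Theta$ by~\eqref{E.PhiTheta}. The first component of~\eqref{E.resinc} vanishes by~\eqref{E.effinc}. By~\eqref{E.dlinc}, the second equals
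\[
\ep J\div u+\pd_lv-u\cdot\pd_l\xi=\ep\big(J\div u-\div(Ju)+u\cdot\nabla J\big)=0\,.\qedhere
\]
\end{proof}

\section{Truncation estimates}\label{S.trunc}

\begin{proof}[Proof of Proposition~\ref{P.app}]
By Propositions~\ref{P.contact}--\ref{P.formalinc}, we have series $u$, $\Phi-\vp_0$ and $\Theta-l$ in $\cA$ (and $p$, in the incompressible case) for which $\cR=0$. Let $f$ be any of them, let $f^{[n]}$ be the sum of its terms with $j+k\le n$, and put $\tau:=\ka^2R$. By~\eqref{E.norm},
\begin{equation}\label{E.coef}
\|f_{jk}\|_\cB\le\|f\|\,(j+k)!\,\tau^{-j-k}\,.
\end{equation}

\medskip\noindent\emph{The residual.} Let $0<\delta\le1/2$, and let $t,\ep$ be complex numbers with $|t|\le\delta\tau$ and $|\ep|\le\delta\tau/n$. For $j+k\le n$ we have $(j+k)!/j!\le n^k$, so the term of index $(j,k)$ has norm at most $\|f\|\delta^{j+k}$. Therefore
\[
\|f^{[n]}-f_{00}\|_\cB\le C\delta
\]
uniformly in $n$. We fix $\delta$ so small that $|\pd_l\Theta^{[n]}-1|\le1/2$ and that $u^{[n]}$ stays in a small compact neighborhood of the range of $U_0$, on which the $A_j$ are holomorphic. By Cauchy's estimate, $\pd_tf^{[n]}$ is uniformly bounded in $\cB$ for $|t|\le\delta\tau/2$.

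Let $\cR_n$ be the expression~\eqref{E.res} or~\eqref{E.resinc} formed with the truncated series, where $\psi$ and $J$ are defined from $\Phi^{[n]}$ and $\Theta^{[n]}$ by~\eqref{E.psi}. On the bidisc $|t|\le\delta\tau/2$, $|\ep|\le\delta\tau/n$, this is a holomorphic function with values in $H^{\sigma-1}$, bounded uniformly in $n$. Since the formal residual is zero, $\cR_n$ vanishes to order at least $n$ at the origin. The Schwarz lemma on complex lines through the origin gives
\begin{equation}\label{E.schwarz}
\|\cR_n\|_{H^{\sigma-1}}\le Ce^{-n}\qquad\text{for}\quad|t|\le T_1:=\frac{\delta\tau}{2e}\,,\quad|\ep|\le\frac{\delta\tau}{en}\,.
\end{equation}

Given a small $\ep>0$, we choose $n:=\lfloor\delta\tau/(e\ep)\rfloor$ and define
\[
u_\app(t,x):=u^{[n]}\big(t,x,l^\ep(t,x)\big)\,,\qquad\text{where}\quad\Theta^{[n]}(t,x,l^\ep)=\Phi^{[n]}(t,x)/\ep\,.
\]
The pressure is defined in the same way. On the torus these functions are periodic, because an integer translation of $x$ changes $l^\ep$ by an integer. At $t=0$ we have $l^\ep=\vp_0/\ep$, so $u_\app(0)=u_0^\ep$ in the incompressible case. In the hyperbolic case $u_\app$ is smooth, because the coefficients of the series are.

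By~\eqref{E.label} and induction, $|(\ep\pd_x)^\alpha[g(x,l^\ep)]|\le C\|g\|_{C^{|\alpha|}}$ for every periodic $g$ and $|\alpha|\le s+1$. The same identity bounds $\ep\pd_tu_\app$. Since $r^\ep$ is the value of $\cR_n/(\ep J)$ at $l^\ep$, the estimates~\eqref{E.app2} follow from~\eqref{E.schwarz}.

\medskip\noindent\emph{The leading term.} For $k\ge2$ and $j+k\le n$, we use $(j+k)!/j!\le(j+k)^2n^{k-2}$ in~\eqref{E.coef}. The sum of these terms is then $O(\ep^2)$. The terms with $k\le1$ and $j+k>n$ have an exponentially small sum. Thus $f^{[n]}=f^{(0)}+\ep f^{(1)}+O(\ep^2)$ in $\cB$, and
\[
\Theta^{(0)}(t,x,l^\ep)-\Phi^{(1)}(t,x)=\vp/\ep+O(\ep)\,,\qquad u_\app=u^{(0)}(t,x,l^\ep)+O(\ep)\,.
\]
By~\eqref{E.defU} and the inverse function theorem, $U$ is of class $C^{s+2}$. This proves~\eqref{E.app1}.

\medskip\noindent\emph{The modulation equations.} Set
\[
\tilde u:=u^{(0)}+\ep u^{(1)}\,,\qquad\widetilde\Theta:=\Theta^{(0)}-\Phi^{(1)}+\ep\big(\Theta^{(1)}-\Phi^{(2)}\big)\,,
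\]
and define $U^\ep$ by $U^\ep(t,x,\widetilde\Theta)=\tilde u$. The residual~\eqref{E.res} of $\tilde u$ and $\vp-\ep\widetilde\Theta$ is $O(\ep^2)$. By the chain rule, it equals
\[
\pd_l\widetilde\Theta\,\Big[\ep\big(\pd_tU^\ep+A_j(U^\ep)\pd_jU^\ep\big)+\big(\pd_t\vp+A(U^\ep,\nabla\vp)\big)\pd_\theta U^\ep\Big]_{\theta=\widetilde\Theta}\,.
\]
The function $U^\ep$ is of class $C^{s+2}$ in all its variables, including $\ep$, and it equals $U$ at $\ep=0$. Expanding to first order in $\ep$ gives~\eqref{E.mod} with $U':=\pd_\ep U^\ep|_{\ep=0}$. The eikonal equation is the term of order zero in $\pd_t\psi+\la=0$.

In the incompressible case, the term of order zero in $\pd_t\psi+u\cdot\nabla\psi=0$ is the first equation in~\eqref{E.modinc}, and $p^{(0)}$ is independent of $l$. The same expansion, applied to~\eqref{E.resinc}, gives the other two equations.
\end{proof}

\section{Discontinuous profiles}\label{S.rough}

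We now prove Theorem~\ref{T.rough}. The energy estimate of Step~3 is no longer available, because the approximate solution is not Lipschitz. Instead, we remove the error by integrating the effective system across the layers, in the variable $y:=\ep l$. We take $y_*=0$; in general one starts the integration at $y_*$.

\subsection{An exact solution of the effective system}

Let $\cA'$ be the space of series
\[
f=\sum_{j,k\ge0}f_{jk}(x,y)\,\frac{t^j}{j!}\,\frac{Y^k}{k!}
\]
whose coefficients are bounded Borel functions on $D'\times\R$. Its norm is given by~\eqref{E.norm}, with the supremum norm and with $R/4$ in place of $R$. Define an operator $\cS$ by $(\cS f)_{j0}:=0$ and
\[
(\cS f)_{j,k+1}(x,y):=(k+1)\int_0^1f_{jk}(x,\zeta y)\,\zeta^k\,d\zeta\,.
\]
The right-hand side is an average, so $N_{n+1}(\cS f)\le\ka^2(R/4)N_n(f)$. By the second inequality in~\eqref{E.vander}, Lemmas~\ref{L.alg} and~\ref{L.comp} hold in $\cA'$ with $\cS$ in place of multiplication by $\ep$.

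Set $y_1:=\ka^2R/16$. For $|t|,|y|\le y_1$, the substitution $Y=y$ turns $f\in\cA'$ into a convergent series, bounded by $2\|f\|$, and all its $(t,x)$-derivatives converge uniformly as well. This substitution respects products, compositions and $(t,x)$-derivatives, and it turns $\cS$ into $\int_0^y$.

Let $V$ be the series given by Proposition~\ref{P.formal}, and let $H^{(k)}$ be the coefficient of $\ep^k$ in $H(V)$. The series $V^{(0)}$, $V^{(1)}$ and $V^{(2)}$ have finite norm when $R$ is replaced by $R/2$, because $2^{-n}(n+2)!/n!$ is bounded. For the same reason, their first derivatives in $(t,x)$ have finite norm for the radius $R/4$. From now on $\ep$ is a small number, and we set
\[
V_\app=(v_\app,z_\app):=\big(V^{(0)}+\ep V^{(1)}+\ep^2V^{(2)}\big)(t,x,y/\ep)\in\cA'\,.
\]
All the functions of $l$ below, including $U_0$ in~\eqref{E.Z}, are evaluated at $l=y/\ep$. This does not change their norms.

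For small $\ep$ we have $\|V_\app-V_\ini\|\le C\ka$, with $C$ independent of $\ka$. The formal equations give $\pd_yv_\app=H^{(0)}+\ep H^{(1)}$. By Taylor's formula in $\ep$, applied before setting $l=y/\ep$, they also give
\[
\big\|H(V_\app)-H^{(0)}-\ep H^{(1)}\big\|+\big\|\cZ(V_\app)-z_\app\big\|=O(\ep^2)\,.
\]
For $X=(X_1,X_2)$ in $\cA'$, consider
\[
\cT_1(X):=\cS\big(H(V_\app+X)-H^{(0)}-\ep H^{(1)}\big)\,,\qquad
\cT_2(X):=\cZ(V_\app+X)-z_\app\,.
\]
The first component is $C\ka$-Lipschitz. The second is estimated as in Section~\ref{S.major}, using that $\|v_\app-v_0\|\le C\ka$. Thus~\eqref{E.triang} holds with a constant independent of $\ka$ and $\ep$, and $\|\cT(0)\|=O(\ep^2)$. We choose first $\ka$ and then $\ep$ small. Lemma~\ref{L.fix} yields a fixed point with $\|X\|=O(\ep^2)$.

After the substitution $Y=y$, the function $(v,u,\xi,J):=V_\app+X$ satisfies $\pd_yv=H$ and $z=\cZ$ for $|t|,|y|\le y_1$. In other words, it solves~\eqref{E.eff}--\eqref{E.init} with $(\ep,l)$ replaced by $(1,y)$. It is analytic in $t$, so Proposition~\ref{P.contact} applies to it through its Taylor series. With $\psi:=\vp_0-y-\pd_t^{-1}\la(u,\xi)$, we obtain
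\begin{equation}\label{E.exact}
\nabla\psi=\xi\,,\qquad\pd_y\psi=-J\,,\qquad\pd_t(J\eta(u))+\div(Jq(u))+\pd_yQ(v,\xi)=0\,.
\end{equation}
Comparing with the formal solution, we also have
\begin{equation}\label{E.compare}
u=u^{(0)}(t,x,y/\ep)+O(\ep)\,,\qquad\psi=\hat\psi+O(\ep^2)\,,\qquad
\hat\psi:=\vp+\ep\Phi^{(1)}-\ep\Theta^{(0)}(t,x,y/\ep)\,.
\end{equation}

\subsection{Proof of Theorem~\ref{T.rough}}

Since $\ka$ is small, the $y$-derivatives of $\psi$ and $\hat\psi$ lie in $[-2,-\frac12]$, and their $x$-gradients are close to $\nabla\vp_0\neq0$. Hence there is $T>0$, independent of $\ep$, such that for $(t,x)$ in a fixed neighborhood of $\overline\Omega$ and $|\rho|\le T$, the equations
\[
\psi(t,x,y)=\rho\qquad\text{and}\qquad\hat\psi(t,x,y)=0
\]
have unique solutions $y=\mathsf y_\rho(t,x)$ and $y=\hat{\mathsf y}(t,x)$ in $(-y_1,y_1)$. We set
\[
u_\rho(t,x):=u\big(t,x,\mathsf y_\rho(t,x)\big)\,,\qquad u^\ep:=u_\rho|_{\rho=0}\,.
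\]
At $t=0$ we have $\mathsf y_0=\vp_0$, so~\eqref{E.compare} gives the stated initial value.

Near any point $x_0$, the functions $\mathsf y_\rho$ and $\hat{\mathsf y}$ increase in the direction $\nabla\vp_0(x_0)$, with difference quotients bounded below uniformly in $\ep$ and $\rho$. By a finite covering and Fubini's theorem, each of these functions $\mathsf y$ satisfies
\begin{equation}\label{E.push}
\int_\Omega\big|g\big(t,x,\mathsf y(t,x)\big)\big|\,dt\,dx\le C\int_{-y_1}^{y_1}\sup_{t,x}|g(t,x,y)|\,dy
\end{equation}
for all bounded $g$ that are continuous in $(t,x)$ and Borel in $y$. Such a $g$ can be approximated by continuous functions in the norm on the right. In particular, for fixed $\ep$, the map $\rho\mapsto u_\rho$ is continuous in $L^1(\Omega)$.

Let $\chi\in C_c^\infty(\Omega)$ and $h\in C_c^\infty((-T,T))$, and put
\[
W(\rho):=\int_\Omega\big(\eta(u_\rho)\,\pd_t\chi+q(u_\rho)\cdot\nabla\chi\big)\,dt\,dx\,.
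\]
We change variables from $\rho$ to $y$ and integrate by parts in $(t,x)$. Using~\eqref{E.exact} and the identity $\eta\,\pd_t\psi+q\cdot\nabla\psi=Q$, we find
\begin{align*}
\int h(\rho)W(\rho)\,d\rho&=\iiint h(\psi)\,J\big(\eta\,\pd_t\chi+q\cdot\nabla\chi\big)\,dt\,dx\,dy\\
&=-\iiint\chi\big(h'(\psi)JQ-h(\psi)\,\pd_yQ\big)\,dt\,dx\,dy
=\iiint\chi\,\pd_y\big(h(\psi)Q\big)\,dt\,dx\,dy=0\,.
\end{align*}
Since $W$ is continuous and $h$ is arbitrary, $W(0)=0$. Thus $u^\ep$ satisfies every compatible conservation law.

It remains to prove convergence. By~\eqref{E.compare} and~\eqref{E.defU},
\[
u^\ep=u^{(0)}(t,x,\mathsf y_0/\ep)+O(\ep)\,,\qquad U(t,x,\vp/\ep)=u^{(0)}(t,x,\hat{\mathsf y}/\ep)\,,\qquad|\mathsf y_0-\hat{\mathsf y}|\le C\ep^2\,.
\]
Given $\delta>0$, choose a continuous function $g(t,x,l)$, periodic in $l$, with $\int_\T\sup_{t,x}|u^{(0)}-g|\,dl\le\delta$. By~\eqref{E.push} and periodicity, replacing $u^{(0)}$ by $g$ changes each of the first two expressions by at most $C\delta$ in $L^1(\Omega)$, uniformly in $\ep$. On the other hand, $g(t,x,\mathsf y_0/\ep)-g(t,x,\hat{\mathsf y}/\ep)$ tends to zero uniformly. Therefore
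\[
\limsup_{\ep\to0}\big\|u^\ep-U(t,x,\vp/\ep)\big\|_{L^1(\Omega)}\le C\delta\,,
\]
and the theorem follows because $\delta$ is arbitrary.\qed

\end{document}
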